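# Statics imply dynamics: large deviations and Hamilton–Jacobi equations for controlled gradient flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Langevin diffusions in growing dimension whose potentials are uniformly semiconvex and may be singular. We prove that a large deviation principle for the invariant measures implies the full sample-path large deviation principle, with the action of the controlled gradient flow as rate function. We also prove that the Hamilton–Jacobi equation of Conforti, Kraaij and Tonon is well posed for every EVI gradient flow on a complete length space. This settles the existence problem they left open and removes their hypothesis on regularized geodesics. As applications we obtain the hydrodynamic limit and dynamical large deviations for ∇φ interfaces with general convex potentials, including hard constraints, and for one-dimensional Riesz gases.

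## 1. Introduction and results

### 1.1 Previous work

Let $\mathcal E$ be an energy on a metric space. The equation

$$f-\lambda Hf=h,\qquad Hf=-\langle\nabla f,\nabla\mathcal E\rangle+\tfrac12|\nabla f|^2,\tag{1.1}$$

is expected to govern the large deviations of a reversible system around its hydrodynamic limit $\dot x=-\nabla\mathcal E(x)$. In this picture $2\mathcal E$ is the equilibrium rate function, and a path costs $\frac12\int|\dot x+\nabla\mathcal E(x)|^2dt$.

The picture has been verified model by model, for instance in [DG, DV, FN, GZ, FK]. The general criteria require dynamical input. Feng and Kurtz [FK] need convergence of nonlinear generators and a comparison principle. Fathi [Fa], building on Mariani [Ma], needs Γ-convergence of energy-dissipation functionals. The lower bound is usually the hard part, because arbitrary paths must be approximated by regular ones.

Motivated by this problem, Conforti, Kraaij and Tonon [CKT1, CKT2] proved a comparison principle for (1.1) on geodesic spaces. They assume an EVI gradient flow and a further hypothesis on directional derivatives [CKT1, Assumption 2.9], which fails already for $\mathcal E(x)=|x|$ on $\mathbb R$. With Tamanini [CKTT] they proved existence for McCann energies on $\mathcal P_2(\mathbb R^d)$, and left existence in metric spaces open.

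We establish the whole picture under semiconvexity, with no dynamical input.

### 1.2 The action

Let $(E,d)$ be complete, let $\mathcal E:E\to(-\infty,\infty]$ be proper and lower semicontinuous (lsc), and put $D=\overline{\operatorname{dom}\mathcal E}$. An *EVI$_\kappa$ flow* is a semigroup $S_t:D\to D$ with continuous orbits, with $S_tD\subset\operatorname{dom}\mathcal E$ for $t>0$, such that

$$\tfrac12\tfrac{d^+}{dt}d^2(S_tx,y)+\tfrac\kappa2d^2(S_tx,y)\le\mathcal E(y)-\mathcal E(S_tx)\qquad(t>0,\ y\in\operatorname{dom}\mathcal E).$$

Put $\omega=\max(0,-\kappa)$ and $q(t)=\int_0^te^{2\omega r}dr$. For a continuous curve $\gamma$ in $D$ define

$$c_t(x,y)=\frac{d^2(S_tx,y)}{2q(t)},\qquad A_{s,t}(\gamma)=\sup_{s=t_0<\dots<t_m=t}\ \sum_kc_{t_{k+1}-t_k}(\gamma_{t_k},\gamma_{t_{k+1}}).\tag{1.2}$$

We show in Section 2 that, when $\mathcal E(\gamma_0)<\infty$,

$$A_{0,T}(\gamma)=\mathcal E(\gamma_T)-\mathcal E(\gamma_0)+\frac12\int_0^T\big(|\dot\gamma_t|^2+|\partial\mathcal E|^2(\gamma_t)\big)dt.\tag{1.3}$$

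Here $|\dot\gamma|$ is the metric speed and $|\partial\mathcal E|$ is the local slope. The right side is $+\infty$ if $\gamma$ is not absolutely continuous. Thus $A$ is the metric form of $\frac12\int|\dot\gamma+\nabla\mathcal E|^2$.

### 1.3 Statics imply dynamics

Let $(E,d)$ be complete and separable, let $\varepsilon_n\to0$, and fix $\omega\ge0$. For each $n$ we are given the following.

* A finite-dimensional Euclidean space $H_n$, a finite group $G_n$ of linear isometries, and a map $\pi_n:H_n\to E$ with
$$d(\pi_n\xi,\pi_n\xi')=\min_{g\in G_n}|\xi-g\xi'|.$$
Examples are isometric embeddings in a Hilbert space ($G_n$ trivial) and empirical measures in Wasserstein space ($G_n$ the permutations).
* A $G_n$-invariant lsc function $U_n:H_n\to(-\infty,\infty]$, bounded below and finite on a nonempty open set, such that $U_n+\frac\omega2|\cdot|^2$ is convex and $e^{-2U_n/\varepsilon_n}$ is integrable.

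Let $m_n\propto e^{-2U_n/\varepsilon_n}d\xi$ be the Gibbs probability measure, and let $X^n$ solve

$$dX^n_t\in-\partial U_n(X^n_t)\,dt+\sqrt{\varepsilon_n}\,dB_t.$$

This equation is well posed in $\overline{\operatorname{dom}U_n}$ and includes reflection at the boundary [Ce, PR]. We write LDP for large deviation principle.

**Theorem 1.** *Suppose that $(\pi_n)_\#m_n$ satisfies the LDP in $E$ with speed $1/\varepsilon_n$ and good rate function $2\mathcal E$. Then:*

1. *$D$ is a length space, and $\mathcal E$ has an EVI$_{-\omega}$ flow $S$ on $D$.*
2. *Let $X_0^n=\xi_n\in\overline{\operatorname{dom}U_n}$ be deterministic, with $\pi_n\xi_n\to x\in D$. Then $\pi_nX^n$ converges in probability in $C([0,T];E)$ to $(S_tx)_{t\le T}$. It satisfies the LDP there with speed $1/\varepsilon_n$. The rate function is good, equals $A_{0,T}(\gamma)$ for curves in $D$ starting at $x$, and is $+\infty$ otherwise.*

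The initial data need not be well prepared, and $\mathcal E(x)=\infty$ is allowed. No formula for $\mathcal E$ is needed. The static LDP must, however, hold in the topology of $d$.

### 1.4 Well-posedness of the Hamilton–Jacobi equation

Let $D=E$. We use the definitions of [CKT1]. The Tataru distance is
$$d_{\rm Ta}(x,\mu)=\inf_{t\ge0}\{t+e^{-\omega t}d(x,S_t\mu)\}.$$
For $a,b>0$, $\rho\in\operatorname{dom}\mathcal E$ and $\mu\in E$, put

$$\psi(x)=\tfrac a2d^2(x,\rho)+b\,d_{\rm Ta}(x,\mu),\qquad\Lambda(x)=a\big[\mathcal E(\rho)-\mathcal E(x)-\tfrac\kappa2d^2(x,\rho)\big],$$

$$g^\dagger=\Lambda+b+\tfrac12\big(a\,d(\cdot,\rho)+b\big)^2,\qquad g^\ddagger=-\Lambda-b+\tfrac12a^2d^2(\cdot,\rho)-ab\,d(\cdot,\rho)-\tfrac12b^2.$$

A bounded upper semicontinuous $u$ is a *subsolution* of (1.1) if for each $\psi$ there are points $x_n$ with
$$(u-\psi)(x_n)\to\sup(u-\psi),\qquad\limsup_n\,(u-\lambda g^\dagger-h)(x_n)\le0.$$
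A bounded lsc $v$ is a *supersolution* if for each $\psi$ there are points $x_n$ with
$$(v+\psi)(x_n)\to\inf(v+\psi),\qquad\liminf_n\,(v-\lambda g^\ddagger-h)(x_n)\ge0.$$

**Theorem 2.** *Let $\mathcal E$ have an EVI$_\kappa$ flow on a complete length space $E$. Let $\lambda>0$ and let $h$ be bounded and uniformly continuous. Then*
$$R_\lambda h(x)=\sup_{\gamma_0=x}\int_0^\infty\lambda^{-1}e^{-t/\lambda}\big[h(\gamma_t)-A_{0,t}(\gamma)\big]dt$$
*is bounded and uniformly continuous, and is both a subsolution and a supersolution of (1.1). Every subsolution $u$ and every supersolution $v$ satisfy $u\le R_\lambda h\le v$.*

No compactness is assumed. Since $R_\lambda h-R_\lambda h'\le\sup(h-h')$, the comparison principle of [CKT1] follows, without Assumption 2.9. By part 1 of Theorem 1, Theorem 2 applies on $D$ to every limit arising in Theorem 1.

### 1.5 Applications

**Interfaces.** In this paragraph and in Section 6, $d$ denotes the dimension. Let $V:\mathbb R\to[0,\infty]$ be convex, lsc and finite near $0$. Assume that
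$$V(s)\ge c|s|^p-C\quad\text{for some }c>0,\ p>\max\{1,\tfrac{2d}{d+2}\}.$$
On $(\mathbb Z/N\mathbb Z)^d$ let $\mathcal H(\phi)=\sum_{x,i}V(\phi(x+e_i)-\phi(x))$ and $d\phi\in-\partial\mathcal H(\phi)dt+\sqrt2\,dB$. With $\bar\phi$ the spatial mean, the profile
$$h^N_t(z)=N^{-1}\big(\phi_{N^2t}(\lfloor Nz\rfloor)-\bar\phi_{N^2t}\big)$$
lies in the mean-zero space $L^2_0(\mathbb T^d)$. Let $\sigma$ be the surface tension, defined in Section 6. Put $\Sigma(h)=\int\sigma(\nabla h)$ on $W^{1,p}$ and $\Sigma=\infty$ elsewhere.

**Theorem 3.** *Suppose that the deterministic profiles $h_0^N$ converge in $L_0^2$ to $h_0\in\overline{\operatorname{dom}\Sigma}$. Then $h^N$ converges in probability to the solution of $\partial_th\in-\partial\Sigma(h)$. It satisfies the LDP in $C([0,T];L^2_0)$ with speed $N^d$ and good rate function*
$$\frac14\int_0^T\|\partial_th+\partial^0\Sigma(h)\|_{L^2}^2\,dt.$$
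*Here $\partial^0\Sigma$ is the subgradient of least norm. The rate is $+\infty$ unless the path starts at $h_0$, is locally absolutely continuous on $(0,T]$, and lies in $\operatorname{dom}\partial\Sigma$ for a.e. $t$.*

Funaki–Spohn [FS] proved the hydrodynamic limit, and Funaki–Nishikawa [FN] the LDP, when $0<c_-\le V''\le c_+$. Hydrodynamic limits are also known for some nonconvex potentials [DNV], and for degenerate convex $C^2$ functions of the full gradient with polynomially growing Hessian [Da]. Those two classes are not contained in ours. Theorem 3 needs no smoothness, strict convexity, symmetry or upper growth bound. For example, it covers uniformly random Lipschitz surfaces, where $V=0$ on $[-1,1]$ and $V=\infty$ elsewhere.

**Riesz gases.** Let $s\in[0,\infty)\setminus\{1\}$. Put $g_0(r)=-\log r$ and $g_s(r)=r^{-s}$ for $s>0$, and let $v\in C^2[0,1]$. On $\{0\le x_1<\dots<x_N\le1\}$ put
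$$U_N=\frac1N\sum_iv(x_i)+\frac1{N^{1+\max(1,s)}}\sum_{i<j}g_s(x_j-x_i).$$
Consider $dx_i=-N\partial_iU_N\,dt+\sqrt{2/\beta_N}\,dB_i$, with reflection at the boundary.

* If $s<1$, assume $\beta_N\to\beta\in(0,\infty]$, and let $\mathcal E(\rho)=\frac12\iint g_s(|x-y|)\,d\rho\, d\rho+\int v\,d\rho+\beta^{-1}\int\rho\log\rho$. The last term is absent when $\beta=\infty$.
* If $s>1$, assume $\beta_N=\beta\in(0,\infty)$, and let $\mathcal E(\rho)=\int F_{s,\beta}(\rho)\,dx+\int v\,d\rho$ be the local free energy of [HLSS].

**Theorem 4.** *Suppose that the deterministic initial empirical measures converge weakly to some $\rho_0$. Then the empirical measures satisfy the LDP in $C([0,T];\mathcal P([0,1]))$ with speed $N\beta_N$. The rate function is good, and on paths starting at $\rho_0$ it equals $\frac12A_{0,T}$, computed from $\mathcal E$ and the distance $W_2$.*

The LDP for Dyson Brownian motion on the line is due to Guionnet–Zeitouni [GZ]; see also [Fo] for logarithmic repulsion and [GNP] for hard rods. For sub-Coulomb Riesz gases with $s>0$, Hess-Childs [HC] proved the upper bound and a partial lower bound. To my knowledge Theorem 4 is new for every admissible $s>0$. It gives the action used in the macroscopic fluctuation theory of [DKM].

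### 1.6 Method and credit

Formula (1.2) makes regularization of paths unnecessary. Over a short time $\tau$, Gaussian concentration shows that reaching $y$ from $x$ costs at least $c_\tau(x,y)$. Sliding the initial point of the flow along a segment achieves essentially this cost. The same sliding construction drives the proof of Theorem 2.

Composing a curve with the flow is a device from [DS, MTV]. Its stochastic version is related to Bismut's formula and to the coupling proofs of Harnack inequalities [ATW]. Passing to the limit in EVI, which gives the hydrodynamic limit, follows [ASZ, BO]; see [MS2] for the general stability theory. The entropy formulation of the static LDP is from [Ma].

## 2. Properties of the action

Put $I(t)=\int_0^te^{\kappa r}dr$. We use the following facts from [MS1, §3] and [AGS, Theorem 1.2.5 and Corollary 2.4.10].

* Solutions of EVI are unique, locally Lipschitz for $t>0$, and satisfy $d(S_tx,S_ty)\le e^{\omega t}d(x,y)$. The energy is bounded below on bounded sets.
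* The slope is lsc and is a strong upper gradient. Where it is finite, $\mathcal E(x)-\mathcal E(S_tx)=t|\partial\mathcal E|^2(x)+o(t)$.
* For $x\in D$, $y\in\operatorname{dom}\mathcal E$ and $t>0$,
$$\tfrac12d^2(S_tx,y)-\tfrac12d^2(x,y)\le I(t)\big[\mathcal E(y)-\mathcal E(S_tx)-\tfrac\kappa2d^2(S_tx,y)\big]-\tfrac12I(t)^2|\partial\mathcal E|^2(S_tx).\tag{2.1}$$

Taking $y=x$ shows that
$$S_tx\to x\text{ as }t\to0,\text{ uniformly on bounded sets of bounded energy.}\tag{2.2}$$

We have $d(S_{s+t}x,z)\le e^{\omega t}d(S_sx,y)+d(S_ty,z)$ and $q(s+t)=e^{2\omega t}q(s)+q(t)$. By Cauchy–Schwarz,
$$c_{s+t}(x,z)\le c_s(x,y)+c_t(y,z).$$
So the sums in (1.2) increase under refinement, and $A$ is additive over adjacent intervals. Each sum is continuous in the curve and in the nodes. Hence $A$ is lsc, and
$$A_{s,t}=\lim_{s'\downarrow s}A_{s',t}=\lim_{t'\uparrow t}A_{s,t'}.$$
In particular $t\mapsto A_{0,t}(\gamma)$ is continuous on $[0,T]$ if $A_{0,T}(\gamma)<\infty$.

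**Proposition 5.** *Formula (1.3) holds if $\mathcal E(\gamma_0)<\infty$. If $A_{0,T}(\gamma)<\infty$, then $\mathcal E(\gamma_t)<\infty$ for all $t\in(0,T]$.*

*Proof.* Suppose $A=A_{0,T}(\gamma)<\infty$. Put $\tau=T/m$ and
$$x_k=\gamma_{k\tau},\quad y_0=x_0,\quad y_{k+1}=S_\tau x_k,\qquad\text{so that}\quad\sum_kd^2(x_k,y_k)\le2q(\tau)A.\tag{2.3}$$
The step curves with values $y_k$ converge uniformly to $\gamma$.

If $\mathcal E(\gamma_0)<\infty$, apply (2.1) to the pairs $(x_k,y_k)$ and sum:
$$\sum_{k<m}\Big[\frac{e^{\kappa\tau}d^2(y_{k+1},y_k)}{2I(\tau)}+\frac{I(\tau)}2|\partial\mathcal E|^2(y_{k+1})\Big]+\mathcal E(y_m)-\mathcal E(\gamma_0)\le\frac{q(\tau)}{I(\tau)}A.$$
The discrete speeds are bounded in $L^2$, and any weak limit dominates $|\dot\gamma|$. By lower semicontinuity and Fatou's lemma, the right side of (1.3) is at most $A$.

For general $\gamma_0$, fix $y\in\operatorname{dom}\mathcal E$, apply (2.1) to $(x_k,y)$ and sum. This gives
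$$I(\tau)\sum_{k=1}^m\mathcal E(y_k)\le C+C\sum_kd(x_k,y_k)\le C+C\sqrt{2mq(\tau)A}.$$
Hence $\int_0^T\mathcal E(\gamma_t)dt<\infty$, so the energy is finite at arbitrarily small times. By the preceding paragraph it is finite at all later times.

Conversely, suppose the right side of (1.3) is finite. Then $\mathcal E\circ\gamma$ is absolutely continuous. Put $j=\frac12|\dot\gamma|^2+\frac12|\partial\mathcal E|^2(\gamma)+(\mathcal E\circ\gamma)'$. For a.e. $t$,
$$\mathcal E(\gamma_{t+\tau})-\mathcal E(S_\tau\gamma_t)=\tau\big[(\mathcal E\circ\gamma)'(t)+|\partial\mathcal E|^2(\gamma_t)\big]+o(\tau).$$
Apply (2.1) to $(\gamma_t,\gamma_{t+\tau})$ and use lower semicontinuity of the slope. We obtain
$$\limsup_{\tau\downarrow0}\frac{d^2(S_\tau\gamma_t,\gamma_{t+\tau})}{2\tau^2}\le j(t).$$
Fix $s$. The function $\delta(r)=d(S_{r-s}\gamma_s,\gamma_r)$ is continuous, vanishes at $s$, and is locally absolutely continuous for $r>s$. It satisfies $\delta'\le\omega\delta+\sqrt{2j}$ a.e. Gronwall's lemma and Cauchy–Schwarz give $c_{t-s}(\gamma_s,\gamma_t)\le\int_s^tj$. Summing over a partition gives $A\le\int_0^Tj$. ∎

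**Lemma 6 (steering).** *Let $D$ be a length space, $x,x'\in D$, $L>d(x,x')$ and $\tau>0$. There is a curve $\gamma$ on $[0,\tau]$ from $x$ to $S_\tau x'$ with*
$$d(\gamma_t,S_tx)\le e^{\omega\tau}L,\qquad A_{0,\tau}(\gamma)\le e^{2\omega\tau}L^2/(2\tau).$$

*Proof.* Let $\zeta:[0,\tau]\to D$ be an $L/\tau$-Lipschitz curve from $x$ to $x'$, and put $\gamma_t=S_t\zeta_t$. Then $d(S_{t-s}\gamma_s,\gamma_t)=d(S_t\zeta_s,S_t\zeta_t)\le e^{\omega\tau}L(t-s)/\tau$. Since $q(r)\ge r$, the bounds follow. ∎

## 3. Proof of Theorem 1

### Step 0. Reduction to smooth potentials

Fix $n$ and let $W=U_n+\frac\omega2|\cdot|^2$. Let $W_\delta$ be its Moreau envelope and $\varrho_r$ a radial mollifier. The potential
$$W_\delta*\varrho_r+\tfrac{a-\omega}2|\cdot|^2$$
is smooth and $G_n$-invariant, and its Hessian is bounded and at least $-\omega$. For fixed $a>0$ and small $\delta$ it exceeds $\frac a4|\xi|^2-C$, because $U_n$ is bounded below.

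Let $r\to0$, then $\delta\to0$, then $a\to0$. The Gibbs measures converge in total variation, by dominated convergence. The path laws started at $\xi_n$ converge weakly. For $r$ and $a$ this is Gronwall's lemma. For $\delta$ it is the convergence of the Yosida penalization of a multivalued SDE ([Ce], [PR, Chapter 4]).

Choose the parameters so that the total variation and Prokhorov errors are below $e^{-n/\varepsilon_n}$. By Strassen's coupling theorem and exponential equivalence [DZ, Theorem 4.2.13], neither the hypothesis nor the conclusion changes. So we assume that each $U_n$ is smooth with bounded Hessian.

### Step 1. Five dimension-free estimates

We often drop the index $n$. Let $X^\xi$ be the solution started at $\xi$, with the same Brownian motion for all $\xi$, and let $Z=\pi X$.

**(M1) Coupling.** Gronwall's lemma gives $|X_t^\xi-X_t^{\xi'}|\le e^{\omega t}|\xi-\xi'|$. By $G_n$-invariance the law of $Z$ depends only on $Z_0$. So two copies can be coupled with $d(Z_t,Z'_t)\le e^{\omega t}d(Z_0,Z_0')$ for all $t$.

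**(M2) Concentration.** For 1-Lipschitz $f$,
$$\operatorname{Var}f(X_t^\xi)\le\varepsilon q(t),\qquad\mathbb P\big(f(X^\xi_t)-\mathbb Ef(X^\xi_t)\ge r\big)\le e^{-r^2/(2\varepsilon q(t))}.$$
Indeed, the transition semigroup satisfies $|\nabla P_sf|\le e^{\omega s}$ by (M1). So the martingale $P_{t-s}f(X_s)$ has quadratic variation at most $\varepsilon q(t)$.

**(M3) Steering.** Put $w=(\xi'-\xi)/\tau$ and $Y_t=X_t^{\xi+tw}$ for $t\le\tau$. Then $Y_0=\xi$, $Y_\tau=X_\tau^{\xi'}$ and $|Y_t-X_t^{\xi'}|\le e^{\omega\tau}|\xi-\xi'|$. The map $(t,\xi)\mapsto X_t^\xi-\sqrt\varepsilon B_t$ is $C^1$. Hence $Y$ solves the SDE with the additional adapted drift $\partial_wX_t^{\xi+tw}$, whose norm is at most $e^{\omega t}|w|$. By Girsanov's theorem,
$$\operatorname{Ent}(\operatorname{Law}Y\mid\operatorname{Law}X^\xi)\le\frac{q(\tau)|\xi-\xi'|^2}{2\varepsilon\tau^2}.$$

**(M4) Stationary oscillations.** If $X_0\sim m_n$ and $f$ is 1-Lipschitz, then
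$$\mathbb P\Big(\sup_{t\le\tau}|f(X_t)-f(X_0)|>r\Big)\le4e^{-r^2/(8\varepsilon\tau)}.$$
It suffices to treat smooth $f$. Let $M$ and $\hat M$ be the martingale parts of $f(X_t)$ and of the reversed process $f(X_{\tau-t})$. Reversibility gives the Lyons–Zheng identity [LZ]
$$2\big(f(X_t)-f(X_0)\big)=M_t-\hat M_\tau+\hat M_{\tau-t}.$$
Both martingales have quadratic variation at most $\varepsilon\tau$. On the event in question one of them exceeds $r/2$ in absolute value.

**(M5) EVI.** On $(\mathcal P_2(H_n),W_2)$ the functional $F_n=\frac{\varepsilon_n}2\operatorname{Ent}(\cdot\mid m_n)$ is geodesically $(-\omega)$-convex. The laws of $X_t$ form its EVI$_{-\omega}$ flow [AGS, §11.2].

We also use the entropy inequality
$$Q(B)\log\frac1{P(B)}\le\operatorname{Ent}(Q\mid P)+\log2.\tag{3.1}$$

### Step 2. Exponential tightness

We use the following criterion [FK, §3.1]. Laws on a complete separable space are exponentially tight if, for all $M,\eta>0$, some finite union of $\eta$-balls has a complement of probability at most $e^{-(M-o(1))/\varepsilon_n}$.

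First let $X_0\sim m_n$. Cover the compact set $\{2\mathcal E\le M\}$ by open $\eta$-balls with centres $z_1,\dots,z_l$. Choose $\tau=T/m$ with $\eta^2/(8\tau)\ge M$. Apply the static upper bound at the times $k\tau$, and (M4) to the functions $d(\pi\,\cdot,z_i)$. Outside an event of the required probability, $Z$ stays within $2\eta$ of one centre on each interval $[k\tau,(k+1)\tau]$. Such paths form finitely many sets of diameter at most $4\eta$. So the stationary laws are exponentially tight.

For $x\in\operatorname{dom}\mathcal E$, the static lower bound gives radii $r_n\to0$ such that
$$\mu_n^x:=m_n\big(\,\cdot\mid d(\pi\xi,x)<r_n\big)\quad\text{satisfies}\quad\limsup_nF_n(\mu_n^x)\le\mathcal E(x).\tag{3.2}$$
These measures are $G_n$-invariant and have bounded support. They satisfy $\mu_n^x\le e^{C_x/\varepsilon_n}m_n$, so the laws of $Z$ started from them are exponentially tight.

Now let $\pi\xi_n\to x\in D$, and choose $x'\in\operatorname{dom}\mathcal E$ near $x$. By (M1), the processes started from $\xi_n$ and from $\mu_n^{x'}$ can be coupled so that, surely,
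$$\sup_{t\le T}d(Z_t,Z_t')\le e^{\omega T}d(x,x')+o(1).\tag{3.3}$$
Since $x'$ can be taken arbitrarily close to $x$, the criterion gives exponential tightness from $\xi_n$.

### Step 3. The limiting flow

Start from $\mu_n^x$, with $x\in\operatorname{dom}\mathcal E$. The laws of $Z$ are tight on every finite time interval. By (M1) and (M2), every 1-Lipschitz $f$ on $E$ satisfies
$$\operatorname{Var}f(Z_t)\le\varepsilon_nq(t)+4e^{2\omega t}r_n^2\to0.$$
So every subsequential limit is a deterministic continuous curve $\gamma$ starting at $x$. Along the subsequence, $d(Z_t,y)\to d(\gamma_t,y)$ in $L^2$ for every $y$.

Let $\mu_{n,t}$ be the law of $X_t$. Apply (3.1) and the static upper bound to small closed balls around $\gamma_t$. This gives
$$\liminf_nF_n(\mu_{n,t})\ge\mathcal E(\gamma_t).\tag{3.4}$$

For $y\in\operatorname{dom}\mathcal E$ we also have
$$W_2(\mu_{n,t},\mu_n^y)\to d(\gamma_t,y).\tag{3.5}$$
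The lower bound holds because $\pi$ is 1-Lipschitz. For the upper bound, take any coupling $(\xi,\xi')$. Choose $g_*\in G_n$ minimizing $|\xi-g_*\xi'|$, and let $g$ be independent and uniform on $G_n$. By invariance, $(g\xi,gg_*\xi')$ is a coupling of the same measures, and its cost is $\mathbb E\,d^2(\pi\xi,\pi\xi')$.

By (M5), inequality (2.1) holds for $F_n$ with $\kappa=-\omega$. Drop the slope term and pass to the limit using (3.2), (3.4) and (3.5):
$$\tfrac12e^{-\omega(t-s)}d^2(\gamma_t,y)-\tfrac12d^2(\gamma_s,y)\le I(t-s)\big[\mathcal E(y)-\mathcal E(\gamma_t)\big]\qquad(s<t).$$
This is an equivalent integral form of EVI [MS1, Theorem 3.3]. Its solutions are unique and depend Lipschitz-continuously on the initial point. The inequality is also preserved under uniform limits. So the whole sequence converges, and the limits extend to an EVI flow $S$ on $D$.

By (3.3) and (M2), whenever $\pi\xi_n\to x\in D$ we have
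$$\sup_{t\le T}d(Z_t,S_tx)\to0\ \text{ in probability},\qquad\mathbb E\,d(Z_t,S_tx)\to0.\tag{3.6}$$
By the static lower bound, every $x\in D$ admits such a sequence $\xi_n$.

It remains to show that $D$ is a length space. Take $x,y\in\operatorname{dom}\mathcal E$ and an optimal coupling $(\xi,\xi')$ of $\mu_n^x$ and $\mu_n^y$. We have $|\xi-\xi'|\ge d(x,y)-o(1)$ surely, so (3.5) at $t=0$ gives $|\xi-\xi'|\to d(x,y)$ in probability. By (M5), $F_n$ is bounded on the laws of $(\xi+\xi')/2$. For $\eta>0$, the set $\{d(\pi\,\cdot,D)\ge\eta\}$ has superexponentially small $m_n$-measure. By (3.1), the midpoint avoids this set with probability tending to one. So the complete space $D$ has approximate midpoints, and is a length space. This proves part 1.

### Step 4. The upper bound near a path

Let $\pi\xi_n\to x\in D$, and write $B(\gamma,\eta)$ for a ball in path space. If $\gamma_0\ne x$, small balls eventually have probability zero. If $\gamma_t\notin D$ for some $t$, small balls have superexponentially small probability. This follows from (3.3), because the process started from $\mu_n^{x'}$ has marginals at most $e^{C_{x'}/\varepsilon_n}m_n$.

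Now let $\gamma$ lie in $D$. Fix $y,z\in D$ and $0<\tau\le T$. By (M1) and (3.6), uniformly over $\xi$ with $d(\pi\xi,y)<\eta$,
$$\mathbb E_\xi\,d(Z_\tau,S_\tau y)\le e^{\omega T}\eta+o(1).$$
If $d(Z_\tau,z)<\eta$, then $d(Z_\tau,S_\tau y)\ge d(z,S_\tau y)-\eta$. So (M2) gives
$$\lim_{\eta\downarrow0}\limsup_n\ \varepsilon_n\log\sup_{d(\pi\xi,y)<\eta}\mathbb P_\xi\big(d(Z_\tau,z)<\eta\big)\le-c_\tau(y,z).$$
Apply the Markov property along a partition, then optimize over partitions:
$$\lim_{\eta\downarrow0}\limsup_n\ \varepsilon_n\log\mathbb P\big(Z\in B(\gamma,\eta)\big)\le-A_{0,T}(\gamma).$$

### Step 5. The lower bound near a path

Let $\gamma_0=x$ and $A=A_{0,T}(\gamma)<\infty$. Use the points (2.3) and put $\delta_k=d(x_k,y_k)$. Choose $\xi_n^k$ with $\pi\xi_n^k\to x_k$, and fix $\eta>0$. For $k<m$ define the event
$$B_k=\Big\{d(Z_\tau,y_{k+1})<\eta,\ \ \sup_{t\le\tau}d(Z_t,S_tx_k)\le e^{\omega\tau}(\delta_k+3\eta)\Big\}.$$

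Let $d(\pi\xi,y_k)<\eta$. For large $n$, some $\xi'$ in the orbit of $\xi_n^k$ satisfies $|\xi-\xi'|\le\delta_k+2\eta$. Let $Y$ be the process in (M3). The law of $\pi X^{\xi'}$ does not depend on $\xi$. So by (3.6), $\pi Y\in B_k$ with probability tending to one, uniformly in $\xi$. Then (M3) and (3.1) give
$$\liminf_n\ \varepsilon_n\log\inf_{d(\pi\xi,y_k)<\eta}\mathbb P_\xi(B_k)\ge-\frac{q(\tau)(\delta_k+2\eta)^2}{2\tau^2}.$$

For $t\le\tau$, both $\delta_k$ and $d(S_tx_k,\gamma_{k\tau+t})$ are at most $\sqrt{2q(\tau)A}$. If the events $B_k$ occur on successive intervals, then $Z$ is within $C(\sqrt\tau+\eta)$ of $\gamma$. Fix $r>0$, take $\tau$ small, apply the Markov property and let $\eta\to0$. By (2.3),
$$\liminf_n\ \varepsilon_n\log\mathbb P\big(Z\in B(\gamma,r)\big)\ge-\big(q(\tau)/\tau\big)^2A.$$
The right side tends to $-A$ as $\tau\to0$.

Steps 4 and 5 give the weak LDP. Step 2 upgrades it to the full LDP with a good rate function [DZ, Theorem 4.1.11 and Lemma 1.2.18]. ∎

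## 4. Proof of Theorem 2

Write $\Phi=R_\lambda h$, and let $\|\cdot\|$ be the supremum norm. Orbits of $S$ have zero action, so $\|\Phi\|\le\|h\|$. For a curve of finite action put
$$\Pi_t(\gamma)=\int_0^te^{-r/\lambda}\big(\lambda^{-1}h(\gamma_r)\,dr-dA_{0,r}(\gamma)\big).$$
Additivity of $A$ gives the dynamic programming identity
$$\Phi(x)=\sup_{\gamma_0=x}\big[\Pi_t(\gamma)+e^{-t/\lambda}\Phi(\gamma_t)\big].\tag{4.1}$$

### 4.1 Uniform continuity

In the definition of $\Phi(x)$ it suffices to consider curves with $\int\lambda^{-1}e^{-t/\lambda}A_{0,t}\,dt\le K:=2\|h\|+1$. Let $\gamma$ be such a curve and let $x'\ne x$. Define $\tilde\gamma$ by steering from $x'$ to $S_\tau x$ on $[0,\tau]$, and by $\tilde\gamma_t=S_\tau\gamma_{t-\tau}$ for $t\ge\tau$. Then
$$A_{0,t}(\tilde\gamma)\le e^{2\omega\tau}\big(d^2(x,x')/\tau+A_{0,t}(\gamma)\big),$$
and $d^2(\tilde\gamma_t,\gamma_t)\le2q(\tau)A_{0,t}(\gamma)$ for $t\ge\tau$. For each $\eta>0$ there is $C_\eta$ with $|h(y)-h(z)|\le\eta+C_\eta d^2(y,z)$. Therefore
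$$\Phi(x)-\Phi(x')\le\frac{e^{2\omega\tau}d^2(x,x')}\tau+(e^{2\omega\tau}-1)K+\frac{2\tau\|h\|}\lambda+\eta+2C_\eta q(\tau)K.$$
Choose $\eta$, then $\tau$, then $d(x,x')$ small.

### 4.2 The value function is a solution

Define the bounded quantity
$$r_\tau(x)=\frac1\lambda\Big[\Phi(S_\tau x)-\frac1\tau\int_0^\tau h(S_tx)\,dt\Big].$$
A $\tau^2$-optimal curve in (4.1) at time $\tau\le1$ has uniformly bounded action, so it stays within $C\sqrt\tau$ of $S_tx$. By uniform continuity of $h$ and $\Phi$, its endpoint $y$ satisfies
$$\Phi(x)\le\Phi(y)-e^{-\tau/\lambda}c_\tau(x,y)-\tau r_\tau(x)+o(\tau),\qquad d(y,S_\tau x)\le C\sqrt\tau.\tag{4.2}$$
If $d(x,x')=O(\tau)$, then (4.1) and Lemma 6 give
$$\Phi(x)\ge\Phi(S_\tau x')-\frac{d^2(x,x')}{2\tau}-\tau r_\tau(x)+o(\tau).\tag{4.3}$$
The errors are uniform in $x$.

Fix a test function $\psi$. The function $d_{\rm Ta}(\cdot,\mu)$ is 1-Lipschitz and increases by at most $\tau$ under $S_\tau$ [CKT1, Lemma 4.3]. With (2.1), this gives
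$$\psi(S_\tau x)\le\psi(x)+I(\tau)\Lambda(S_\tau x)+b\tau.\tag{4.4}$$
Note that $\Lambda$ and $g^\dagger$ are bounded above on bounded sets, and that $I(\tau)\sim\tau$.

*Subsolution.* Let $M=\sup(\Phi-\psi)$, and choose $x=x_\tau$ with $(\Phi-\psi)(x)\ge M-\tau^2$. These points form a bounded set. Put $z=z_\tau=S_\tau x$, take $y$ from (4.2), and let $\delta=d(y,z)$. Then
$$\psi(y)\le\psi(z)+(a\,d(z,\rho)+b)\delta+\tfrac a2\delta^2.$$
Maximizing over $\delta$ gives
$$\psi(y)-e^{-\tau/\lambda}c_\tau(x,y)\le\psi(z)+\tfrac\tau2(a\,d(z,\rho)+b)^2+o(\tau).$$
Combining this with (4.2) and (4.4), we get
$$M\le(\Phi-\psi)(y)+I(\tau)\big[g^\dagger(z)-r_\tau(x)\big]+o(\tau).$$
It follows that $(\Phi-\psi)(y)\to M$, and hence $(\Phi-\psi)(z_\tau)\to M$. It also follows that $g^\dagger(z_\tau)\ge r_\tau(x_\tau)-o(1)$. In particular $z_\tau$ is a maximizing family of bounded energy.

Now repeat the argument, choosing the points $x_\tau$ from this family. By (2.2), $\lambda r_\tau(x_\tau)=(\Phi-h)(z_\tau)+o(1)$. The new points $z_\tau$ verify the subsolution condition.

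*Supersolution.* Let $m=\inf(\Phi+\psi)$, choose $x=x_\tau$ with $(\Phi+\psi)(x)\le m+\tau^2$, and put $\ell=d(x,\rho)$. Since $E$ is a length space, there is $x'$ with
$$d(x,x')\le a\tau\ell+\tau^2,\qquad d(x',\rho)\le(1-a\tau)\ell+\tau^2.$$
Then $\psi(x')\le\psi(x)-\tau a^2\ell^2+\tau ab\ell+o(\tau)$. Put $z=z_\tau=S_\tau x'$. By (4.3) and (4.4),
$$m\le(\Phi+\psi)(z)\le m+I(\tau)\big[\Lambda(z)+b-\tfrac12a^2\ell^2+ab\ell+r_\tau(x)\big]+o(\tau).$$
So $z_\tau$ is a minimizing family of bounded energy. Repeat the argument with $x_\tau$ chosen from this family. Now (2.2) gives $\ell=d(z,\rho)+o(1)$ and $\lambda r_\tau(x)=(\Phi-h)(z)+o(1)$. Hence $(\Phi-h)(z_\tau)\ge\lambda g^\ddagger(z_\tau)-o(1)$.

### 4.3 Every subsolution lies below Φ

Take $\mu=\rho$, let $b\to0$ and choose a diagonal sequence. This shows that both viscosity conditions also hold with $b=0$, because near-optimizers stay in a bounded set on which the terms containing $b$ vanish uniformly. Only these quadratic tests are used below.

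Let $u$ be a subsolution and fix $T,\eta>0$. Choose $a_T$ so large that $|h(x)-h(y)|\le\eta$ whenever $\frac{a_T}2d^2(x,y)\le2\|u\|+1$. Put
$$a_t=a_Te^{2\omega(T-t)},\qquad\bar u(t,\rho)=\sup_x\big[u(x)-\tfrac{a_t}2d^2(x,\rho)\big].$$
This function is continuous on $[0,T]\times E$, and $u\le\bar u\le\|u\|$.

*One step.* Fix $t<T$ and $\rho\in\operatorname{dom}\mathcal E$, and write $a=a_t$. Let $x_n$ be the maximizing sequence given by the subsolution condition. That condition bounds $\mathcal E(x_n)$ from above. After extraction, $\ell_n=d(x_n,\rho)\to\ell$ and $\mathcal E(x_n)\to e_*\in\mathbb R$. Since $\liminf u(x_n)\ge\bar u(t,\rho)$,
$$\bar u(t,\rho)-h(\rho)-\eta\le\lambda G,\qquad G:=a\big[\mathcal E(\rho)-e_*-\tfrac\kappa2\ell^2\big]+\tfrac12a^2\ell^2.\tag{4.5}$$

Choose $n=n(\tau)\to\infty$ so that $x_n$ is $\tau^2$-optimal. Choose $\rho'$ with $d(\rho,\rho')\le a\tau\ell_n+\tau^2$ and $d(\rho',x_n)\le(1-a\tau)\ell_n+\tau^2$. Then $z=S_\tau\rho'$ tends to $\rho$. By (2.1) and lower semicontinuity of $\mathcal E$,
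$$\tfrac12d^2(z,x_n)\le\tfrac12\ell_n^2+\tau\big[-a\ell^2+e_*-\mathcal E(\rho)-\tfrac\kappa2\ell^2\big]+o(\tau).$$
Use $x_n$ as a competitor for $\bar u(t+\tau,z)$. Since $a_{t+\tau}=a(1-2\omega\tau)+o(\tau)$,
$$\bar u(t+\tau,z)\ge\bar u(t,\rho)+\tau\big[G+\tfrac12a^2\ell^2+(\kappa+\omega)a\ell^2\big]+o(\tau).$$
Here $\kappa+\omega\ge0$. By Lemma 6, a curve staying within $o(1)$ of $\rho$ joins $\rho$ to $z$ with action $\alpha\le\frac\tau2a^2\ell^2+o(\tau)$. With (4.5), we obtain
$$\bar u(t+\tau,z)-\bar u(t,\rho)-\alpha\ge\frac\tau\lambda\big[\bar u(t,\rho)-h(\rho)-\eta\big]+o(\tau).\tag{4.6}$$

*Continuation.* Fix $x_0\in\operatorname{dom}\mathcal E$. Consider the finite-action curves $\gamma:[0,t]\to E$ from $x_0$, with $t\le T$, such that
$$\bar u(0,x_0)\le\Pi_t(\gamma)+e^{-t/\lambda}\bar u(t,\gamma_t)+2\eta(1-e^{-t/\lambda}).\tag{4.7}$$
Order them by extension. The curve with $t=0$ qualifies, and (4.7) bounds all their actions by one constant $C$.

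Suppose that the union of a chain is defined on $[0,t_*)$. For $s<t<t_*$ we have $d(\gamma_t,S_{t-s}\gamma_s)\le\sqrt{2Cq(t_*-s)}$, and $S_{t-s}\gamma_s$ converges as $t\uparrow t_*$. So $\gamma_t$ is Cauchy. The completed curve has finite action and satisfies (4.7) by continuity. By Zorn's lemma there is a maximal curve.

Its endpoint has finite energy by Proposition 5. If its final time were less than $T$, we could append the curve in (4.6). This would increase the right side of (4.7) by at least $e^{-t/\lambda}\eta\tau/\lambda+o(\tau)$, contradicting maximality. So (4.7) holds at time $T$, and (4.1) gives
$$\bar u(0,x_0)\le\Phi(x_0)+e^{-T/\lambda}(\|u\|+\|h\|)+2\eta.$$
By continuity this holds for all $x_0\in E$. Since $u\le\bar u$, and $T$ and $\eta$ are arbitrary, $u\le\Phi$.

### 4.4 Every supersolution lies above Φ

Define $a_t$ as above with $v$ in place of $u$, and put
$$\underline v(t,\rho)=\inf_x\big[v(x)+\tfrac{a_t}2d^2(x,\rho)\big]\le v(\rho).$$
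Fix $t<T$ and $\rho\in\operatorname{dom}\mathcal E$, and write $a=a_t$. As before, there is a minimizing sequence with $d(x_n,\rho)\to\ell$, $\mathcal E(x_n)\to e_*\in\mathbb R$ and
$$\lambda G\le\underline v(t,\rho)-h(\rho)+\eta,\qquad G:=a\big[e_*-\mathcal E(\rho)+\tfrac\kappa2\ell^2\big]+\tfrac12a^2\ell^2.$$

Write $a'=a_{t+\tau}$. For small $\tau$ and any $y$, use the triangle inequality and maximize over $d(y,S_\tau\rho)$. This gives
$$\underline v(t+\tau,y)-c_\tau(\rho,y)\le v(x_n)+\frac{a'\,d^2(S_\tau\rho,x_n)}{2(1-a'q(\tau))}.$$
Apply (2.1), let $n\to\infty$, and expand in $\tau$ using lower semicontinuity of $\mathcal E$. Uniformly in $y$,
$$\underline v(t+\tau,y)-c_\tau(\rho,y)\le\underline v(t,\rho)+\tau\big[G-(\kappa+\omega)a\ell^2\big]+o(\tau).$$

Let $\gamma$ have finite action on $[0,T]$. By Proposition 5 we may take $\rho=\gamma_t$ and $y=\gamma_{t+\tau}$ for every $t\in(0,T)$. Since $c_\tau(\gamma_t,\gamma_{t+\tau})\le A_{t,t+\tau}(\gamma)$, the continuous function
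$$t\mapsto\Pi_t(\gamma)+e^{-t/\lambda}\big(\underline v(t,\gamma_t)+\eta\big)$$
has nonpositive upper right derivative everywhere on $(0,T)$. It is therefore nonincreasing. By (4.1),
$$\Phi\le v+\eta+e^{-T/\lambda}(\|v\|+\|h\|).$$
Hence $\Phi\le v$. ∎

## 5. Proof of Theorem 4

Give $\mathbb R^N$ the norm $|x|^2=N^{-1}\sum x_i^2$, and embed it in $E=L^2(0,1)$ as step functions. An ordered configuration is sent to the quantile function of its empirical measure. Quantile functions identify $(\mathcal P([0,1]),W_2)$ isometrically with a compact subset of $E$, and $W_2$ metrizes weak convergence there.

Extend $U_N$ by $+\infty$. Since $g_s$ is convex, the structural assumptions of Theorem 1 hold with $\omega=\|v''\|_\infty$ and $\varepsilon_N=2/(N\beta_N)$. It remains to quote the static LDP, with speed $N\beta_N$ and rate $\mathcal E-\min\mathcal E$.

For $s>1$ this is the empirical-measure LDP of [HLSS, Theorem 1.3]. For $s<1$ it is [Ga, Corollary 1.3 and Proposition 2.1], which cover lsc pair interactions that are bounded below.

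When $\beta=\infty$, that result also requires each finite-energy measure to be a limit of finite-entropy measures whose energies have no larger upper limit. To check this, contract the measure slightly towards $1/2$ and mollify. The interaction energy is continuous under dilation. It does not increase under mollification, because $g_s$ is conditionally positive definite.

Smooth positive densities have finite energy in both cases, so $D=\mathcal P([0,1])$. Theorem 1 now applies. ∎

## 6. Proof of Theorem 3

Let $H_N\subset L_0^2$ be the space of mean-zero step functions. Put $U_N(h)=N^{-d}\mathcal H(Nh)$ and $\varepsilon_N=2N^{-d}$. Then $h^N$ is the process of Theorem 1, with $\omega=0$.

For a convex energy on a Hilbert space, the EVI flow is the subgradient flow, and (1.3) equals $\frac12\int\|\dot\gamma+\partial^0\mathcal E(\gamma)\|^2$ [Br, Lemme 3.3 and Théorème 3.6]. So Theorem 3 follows from the next proposition. Static results of this kind are due to [DGI] and [Sh]. We include a proof under our exact hypotheses.

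Let $Q_\ell=\{0,\dots,\ell-1\}^d$ and $\|\psi\|_\ell^2=\ell^{-d}\sum_{Q_\ell}\psi^2$. For $u\in\mathbb R^d$ and an edge $e$ in direction $i$, write $u_e=u_i$. Define
$$Z_\ell(u,\delta)=\int_{\|\psi\|_\ell\le\delta\ell}e^{-\sum_{e\subset Q_\ell}V(u_e+\nabla_e\psi)}d\psi,$$
$$\sigma_\delta(u)=\liminf_{\ell\to\infty}\big(-\ell^{-d}\log Z_\ell(u,\delta)\big),\qquad\sigma=\sup_{\delta>0}\sigma_\delta.$$

**Proposition 7.** *The function $\sigma$ is convex and lsc. The Gibbs measures satisfy the LDP in $L_0^2$ with speed $N^d$ and good rate function $\Sigma-\min\Sigma$.*

*Proof.* Let $\mathfrak m_N$ be the image of $e^{-\mathcal H}d\phi$ under $\phi\mapsto N^{-1}\phi(\lfloor N\cdot\rfloor)\in L^2$. It is the product of a finite measure on $L_0^2$ and Lebesgue measure on the mean. We prove exponential tightness of the first factor. We also prove that $N^{-d}\log\mathfrak m_N(B(h,r))\to-\Sigma(h)$ as $N\to\infty$ and then $r\to0$, for both upper and lower limits. The mean does not affect these exponential rates, so the proposition follows by normalization.

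**(a) Tightness.** On a connected set of $n$ sites, use as coordinates the mean and the gradients along a spanning tree. Since $e^{-V/2}$ is integrable, the integral of $e^{-\mathcal H/2}$ per unit length of the mean is at most $C_0^n$. Hence $\sigma_\delta\ge-\log C_0$. Also, the mean-zero fields with $\mathcal H>LN^d$ have mass at most $(C_0e^{-L/2})^{N^d}$.

We may assume $p\le2$. For mean-zero fields with $\mathcal H\le LN^d$, the multilinear interpolations are bounded in $W^{1,p}$, which embeds compactly in $L^2$. The squared interpolation error is at most
$$CN^{-d-2}\Big(\sum_e|\nabla_e\phi|^p\Big)^{2/p}\le C_LN^{-d-2+2d/p}\to0.$$
This proves exponential tightness, and also the upper bound at every $h\notin W^{1,p}$.

**(b) Upper bound.** Adding a linear function to $\psi$ gives
$$\sigma_\delta(u')\ge\sigma_{\delta+\sqrt d|u-u'|}(u).\tag{6.1}$$
In particular $\sigma$ is lsc.

Let $h\in W^{1,p}$, and divide the torus into cubes $Q$ of side $1/k$. Let $u_Q$ be the average of $\nabla h$ on $Q$. Let $a_Q$ be the affine function with gradient $u_Q$ and the same average on $Q$ as $h$. Put
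$$\delta_Q=k\Big(k^d\int_Q|h-a_Q|^2\Big)^{1/2}.$$
By the Sobolev–Poincaré inequality and Lebesgue differentiation, $u_Q\to\nabla h(z)$ and $\delta_Q\to0$ along the cubes containing $z$, for a.e. $z$.

Place a lattice cube of side $\ell=\lfloor N/k\rfloor-1$ inside each $Q$. Let $r<k^{-2-d/2}$ and let $N$ be large. Every field in $B(h,r)$ then satisfies $\|\phi-Na_Q(\cdot/N)\|_\ell\le(\delta_Q+1/k)\ell$ on that lattice cube. Discard all edges not inside a lattice cube. The remaining $O(kN^{d-1})$ sites have polynomially bounded values, so they contribute a factor $e^{o(N^d)}$. Therefore
$$\limsup_NN^{-d}\log\mathfrak m_N(B(h,r))\le-k^{-d}\sum_Q\sigma_{\delta_Q+1/k}(u_Q).$$
By (6.1) and Fatou's lemma, the upper limit of the right side as $k\to\infty$ is at most $-\Sigma(h)$.

**(c) Pinning the boundary.** Let $J$ be the interior of $\{V<\infty\}$. Fix a compact interval $K\subset J$, and $r_0,M>0$ such that $V\le M$ within distance $2r_0$ of $K$. Integrating over $|\psi|\le r_0$ shows that $\sigma$ is finite on $K^d$.

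*Claim. For $u\in K^d$ and $0<\theta<1/2$, there are $\ell\ge1/\theta$ and a bounded set $\Omega$ of fields on $Q_\ell$, all with $|\psi|\le r_0$ at boundary sites, such that*
$$\int_\Omega e^{-\sum_eV(u_e+w_e+\nabla_e\psi)}d\psi\ge e^{-\ell^d(\sigma(u)+C\theta)}\quad\text{whenever }\max_e|w_e|\le r_0\theta.\tag{6.2}$$
*The constant $C$ depends only on $d$ and $M$.*

Put $\alpha=r_0\theta^2$ and $\delta=\alpha\sqrt\theta$. Choose $\ell\ge1/\theta$ with $Z_\ell(u,\delta)\ge e^{-\ell^d(\sigma(u)+\theta)}$. Let $j(x)\ge1$ be the lattice distance from $x$ to the complement of $Q_\ell$. Set
$$\chi(x)=(1-\theta)\min\Big\{1,\frac{j(x)}{\theta\ell}\Big\},\qquad\tilde\psi(x)=\chi(x)\,\alpha\ell\tanh\frac{\psi(x)}{\alpha\ell}.$$
Let $\Omega$ be the image of $\{\|\psi\|_\ell\le\delta\ell\}$ under the injective map $\psi\mapsto\tilde\psi$. At boundary sites $|\tilde\psi|\le\alpha/\theta\le r_0$. Since $\log\tanh'(s)\ge-s^2$ and $\sum_{j\le\theta\ell}\log(\theta\ell/j)\le\theta\ell$, the Jacobian is at least $e^{-C\theta\ell^d}$.

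On an edge $e=(x,y)$, the mean value theorem gives $\nabla_e\tilde\psi=t_e\nabla_e\psi+s_e$, where
$$t_e\ge0,\qquad|s_e|\le r_0\theta,\qquad\theta\le1-t_e\le1-\chi(x)+\frac{\psi(x)^2+\psi(y)^2}{\alpha^2\ell^2}.$$
Thus $\sum_e(1-t_e)\le C\theta\ell^d$ and $|w_e+s_e|/(1-t_e)\le2r_0$. Convexity gives
$$V(u_e+w_e+\nabla_e\tilde\psi)\le t_eV(u_e+\nabla_e\psi)+(1-t_e)M.$$
Since $V\ge0$, a change of variables proves (6.2).

**(d) Lower bound for smooth profiles.** Let $h$ be smooth with $\nabla h\in K^d$. Divide the torus into equal cubes $Q$ on which $\nabla h$ oscillates by at most $r_0\theta$. On each cube choose a value $u_Q$ of $\nabla h$ such that $\sigma(u_Q)$ is at most the average of $\sigma(\nabla h)$ over $Q$. Pack $NQ$ with disjoint translates of the block given by the claim for $u_Q$. Only $o(N^d)$ sites are left over.

Consider the fields $\phi=Nh(\cdot/N)+\psi$, where $\psi\in\Omega$ on each block and $|\psi|\le r_0$ at the leftover sites. Their profiles converge uniformly to $h$. At most $C\theta N^d+o(N^d)$ edges are not inside a block, and each of them costs at most $M$. Multiply the bounds (6.2) and let $\theta\to0$. For every $r>0$ we obtain
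$$\liminf_NN^{-d}\log\mathfrak m_N(B(h,r))\ge-\Sigma(h).$$

**(e) Convexity and general profiles.** The same packing of $Q_L$, with $w=0$, shows that for $u\in J^d$
$$\sigma(u)=\sup_\delta\limsup_L\big(-L^{-d}\log Z_L(u,\delta)\big).$$
By Prékopa's theorem $Z_L(\cdot,\delta)$ is log-concave, so $\sigma$ is convex on $J^d$.

Outside $\bar J^d$ we have $\sigma=\infty$. Indeed, finite energy then forces the gradients of $\psi$ in some direction to have one sign and to stay away from zero. This contradicts $\|\psi\|_\ell\le\delta\ell$ for small $\delta$.

For $0<s<1$, the substitution $\psi\mapsto s\psi$ and convexity of $V$ give
$$\sigma(su)\le\sigma(u)+d(1-s)V(0)-\log s.\tag{6.3}$$
With lower semicontinuity, this gives $\sigma(u)=\lim_{s\uparrow1}\sigma(su)$. So $\sigma$ is convex on $\mathbb R^d$.

Finally, let $\Sigma(h)<\infty$. The mollifications of $sh$ have gradients in compact subsets of $J^d$. By Jensen's inequality and (6.3), their energies are at most $\Sigma(h)+o(1)$ as $s\uparrow1$. They approximate $h$ in $L^2$, so (d) gives the lower bound at $h$. ∎
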